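\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\Risk}{\mathcal R}
\newcommand{\hf}{\hat f}
\newcommand{\hg}{\hat g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Rates of convergence in quasi-concave density estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum R\'enyi entropy estimator of Koenker and Mizera fits a density $f$ on $\RR^d$ under the constraint that $f^{-1/r}$ be convex. For every $d$ and every $r>d+1$, its maximum risk in squared Hellinger distance is shown to be of order $n^{-\min\{\nu,\,r-d-1\}}$, where $\nu=4/5$ for $d=1$ and $\nu=2/(d+1)$ for $d\ge2$. An additional factor $\log n$ is present at the transition point when $d\ge2$; above that point it remains undecided only for $d=2$. For $d<r<d+1$ the estimator, although Fisher consistent, is inconsistent.
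\end{abstract}

\section{Introduction.}

This paper determines how fast the shape constrained density estimators of Koenker and Mizera (2010) converge. These estimators replace the likelihood by a criterion dual to a R\'enyi entropy, and can thereby fit densities with algebraic tails by solving a convex problem. Koenker and Mizera established duality, existence and Fisher consistency, and left the asymptotic theory open.

The closest subsequent work is that of Han and Wellner (2016). For the constraint that $f^{-1/r}$ be convex they proved consistency when $r>d+1$, and also when $d<r\le d+1$ provided the true density satisfies the constraint with some index above $d+1$. In dimension one they obtained pointwise limit distributions. They list global rates, and their uniformity, as an open problem. Doss and Wellner (2016) note that such rates are unknown even for $d=1$, and anticipate that they are suboptimal for $d\ge3$.

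More is known about maximum likelihood. Put
\[
\nu=4/5\quad(d=1),\qquad \nu=2/(d+1)\quad(d\ge2).
\]
Kim and Samworth (2016) showed that no estimator of a log-concave density has maximum squared Hellinger risk of smaller order than $n^{-\nu}$. The log-concave maximum likelihood estimator attains this order for $d=1$, and attains it within a factor $\log n$ otherwise; see their paper for $d\le3$ and Kur, Dagan and Rakhlin (2019) for $d\ge4$. For the heavier-tailed classes, where the likelihood problem is not convex, corresponding rates were found by Doss and Wellner (2016) for $d=1$ and, up to logarithms, by Han (2021) in higher dimensions.

We show that the R\'enyi estimators attain the order $n^{-\nu}$ when $r>d+1+\nu$, with no logarithm unless $d=2$. For $d+1<r<d+1+\nu$ they are slower, and we find their exact order there as well. Section~\ref{s:est} recalls the estimators and Section~\ref{s:risk} states the results. Proofs are collected in the Appendix.

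\section{R\'enyi estimators of quasi-concave densities.}\label{s:est}

\subsection{The primal problem.}
Throughout, $r>1$ and $r\ge d$. Let $\FF_r$ be the class of probability densities $f=g^{-r}$ on $\RR^d$ with $g:\RR^d\to[0,\infty]$ closed and convex. These are the $\rho$-concave densities with $\rho=-1/r$. Each $\FF_r$ contains all log-concave densities.

Let $X_1,\dots,X_n$, $n>d$, be a sample from $f\in\FF_r$, with empirical measure $P_n$ and convex hull $\HH$. The R\'enyi estimator of order $\alpha=1-1/r$ is $\hf=\hg^{-r}$, where $\hg$ solves
\begin{equation}\label{primal}
\frac1n\sum_{i=1}^n g(X_i)+\frac1{r-1}\int g^{1-r}\,dx=\min_g!\qquad\mbox{subject to $g\ge0$ convex.}
\end{equation}
By Theorems 2.1 and 4.1 of Koenker and Mizera (2010), the solution almost surely exists, is unique, and is the lower convex hull of the points $(X_i,\hg(X_i))$. Thus $\hg$ is polyhedral on $\HH$ and infinite elsewhere.

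\subsection{The dual constraint.}
We use optimality only in the following form. It restates the dual constraint of Koenker and Mizera (2010) and appears also in Han and Wellner (2016).

\begin{proposition}\label{p:var}
The function $\hg$ is positive on $\HH$. The functional $\Lambda(\varphi)=P_n\varphi-\int_{\HH}\varphi\hf\,dx$ is nonnegative for every finite convex $\varphi$ on $\HH$. It vanishes at $\hg$ and at every affine function.
\end{proposition}

In particular, $\hf$ is a density whose mean is the sample mean. This is what makes the estimator vulnerable to heavy tails.

\section{The risk of the estimators.}\label{s:risk}

Write $H^2(\hf,f)=\int(\hf^{1/2}-f^{1/2})^2dx$ and
\[
\Risk_n=\sup_{f\in\FF_r}\E_fH^2(\hf,f),\qquad r_*=d+1+\nu .
\]
The symbols $\lesssim$, $\gtrsim$ and $\asymp$ conceal positive constants depending only on $d$ and $r$.

\subsection{Rates of convergence.}

\begin{theorem}\label{t:main}
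Suppose that $r>d+1$. For all sufficiently large $n$,
\[
\Risk_n\asymp
\begin{cases}
n^{-(r-d-1)},&\text{if } r<r_*,\\
n^{-\nu}\log n,&\text{if } r=r_*\text{ and }d\ge2,\\
n^{-\nu},&\text{if } r\ge r_*\text{ and }d=1,\text{ or }r>r_*\text{ and }d\ge3.
\end{cases}
\]
In the remaining case, $d=2$ and $r>r_*$, we have $n^{-2/3}\lesssim\Risk_n\lesssim n^{-2/3}\log n$.
\end{theorem}

No condition is placed on the support, the smoothness or the moments of $f$. Combining the theorem with the lower bound of Kim and Samworth (2016) identifies the minimax rate.

\begin{corollary}
Let $d\ge3$ and $r>r_*$. The minimax risk in squared Hellinger distance is of exact order $n^{-2/(d+1)}$, both over $\FF_r$ and over the log-concave densities. The solution of the convex problem (\ref{primal}) attains this order.
\end{corollary}

For $d\ge4$ the earlier upper bounds known to us carry a logarithmic factor, even for the log-concave class.

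\subsection{Heavier tails.}

\begin{theorem}\label{t:heavy}
Suppose that $d\le r\le d+1$. There are $f\in\FF_r$ and $c>0$ such that, for all sufficiently large $n$,
\[
\mathbb P_f\{H^2(\hf,f)\ge c\}\ge
\begin{cases}
c,&\text{if }d<r<d+1,\\
c/\log n,&\text{if }r=d\text{ or }r=d+1.
\end{cases}
\]
\end{theorem}

Fisher consistency therefore does not imply consistency, and the extra tail condition of Han and Wellner cannot be dropped when $d<r<d+1$. The Hellinger estimator, $\alpha=1/2$, has no polynomial rate over its own model in dimension one or two. On the line, the order $n^{-4/5}$ is attained precisely when $\alpha\ge9/14$.

\subsection{The role of the tails.}
The usual argument would insert the true $g$ into Proposition~\ref{p:var}. This controls a version of the Hellinger distance weighted by $g$. When $r$ is small, that quantity is dominated by the tails and converges more slowly than $H^2$.

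We use instead two test functions for each level set of $g$. One raises $\hg$ to the tangent planes of $g$ at points of the level set. The other lowers $\hg$ toward $g$ on the level set, and elsewhere only as much as convexity requires. Neither vanishes in the tails, but both can be large there only if the estimate is inaccurate near the level set. Their fluctuations can then be absorbed into the error being bounded. The threshold $r_*$ comes from the volume of the part of a convex body that can be cut off by small caps.

\section{Extensions and conclusions.}

The polynomial order of the maximum risk is now known for all $r\ge d$, but three finer questions are not settled here. For $d=2$ and $r>11/3$ our bounds differ by a factor $\log n$. At $r=d$ and $r=d+1$ we have only a lower bound, and do not decide whether the risk tends to zero. Finally, the lower bounds for $d+1<r<r_*$ come from rare samples with a remote observation, so the rate in probability may be faster there than the rate in expectation.

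\appendix
\section{Proofs}

\begin{proof}[Proof of Proposition \ref{p:var}]
Comparing $\hg$ with $\hg+\eps$ and letting $\eps\downarrow0$ gives $\int\hg^{-r}\le1$. Since $\hg$ is Lipschitz on $\HH$ and $r\ge d$, it cannot vanish at any point. A finite convex function on a polytope is bounded, so we may differentiate the objective along $\hg+\eps\varphi$ and $(1\pm\eps)\hg$ at $\eps=0+$.
\end{proof}

Sections \ref{a:norm}--\ref{a:upper} prove the upper bounds of Theorem~\ref{t:main}; there $\gamma=r-d>1$. Lebesgue measure is written $|\cdot|$, and sums over $s$, $t$, $T$ and $R$ run over integer powers of $2$. Put $\Psi(x)=\min\{1,x^{-\nu}\}$, multiplied by $\log(e+x)$ if $d=2$, and
\[
\Theta(x)=\begin{cases}
\min\{1,x^{1-\gamma}\},&\gamma<1+\nu,\\
\min\{1,x^{-\nu}\}\log(e+x),&\gamma=1+\nu,\ d\ge2,\\
\Psi(x),&\text{otherwise.}
\end{cases}
\]
We must show $\Risk_n\lesssim\Theta(n)$. Note that $\Psi\lesssim\Theta$, and that for $y\ge1$
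\begin{equation}\label{reg}
\Psi(x/y)\le y^\nu\Psi(x),\qquad \Theta(x/y)\le y^\nu\Theta(x).
\end{equation}

\subsection{Normalization.}\label{a:norm}
Let $f=g^{-r}\in\FF_r$ and $K_t=\{g\le t\}$. Then $\inf g>0$. Otherwise, contract a ball on which $g$ is bounded, by the factor $\eps$, toward a point where $g\le\eps$. This gives $\int f\ge c\eps^{d-r}$ for every small $\eps$, which is impossible. The level sets are convex with finite volume, and have interior for large $t$; so they are compact. By scale equivariance we may assume $\min g=1$. Then $|K_2|\le2^r$, and contraction toward a minimizer gives
\begin{equation}\label{vol}
|K_t|\lesssim t^d\qquad(t>0).
\end{equation}

Now fix a dyadic $R\ge2$. Until the last step of Section~\ref{a:upper} we replace $X_i$, $g$, $\hg$ by $X_i/R$, $g(R\,\cdot)/R$, $\hg(R\,\cdot)/R$. We keep the notation $f=g^{-r}$, $\hf=\hg^{-r}$, $K_t$ and $\HH$ for the rescaled objects. The bound (\ref{vol}) persists, and now $\min g=1/R$. Set
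\[
m=nR^{-\gamma},\qquad Q=f\,dx,\qquad Q_m=m^{-1}\sum_i\delta_{X_i}.
\]
Then $\E Q_m=Q$, and Proposition~\ref{p:var} holds for $\Lambda(\varphi)=Q_m\varphi-\int\varphi\hf$. On the layer $L_t=K_t\setminus K_{t/2}$ we have $f\asymp t^{-r}$. All integrals are over $\{g<\infty\}$, which contains $\HH$.

Let $u=g-\hg$ and $d\mu=(\hf^{1/2}-f^{1/2})^2dx$. Let $\mu_+$ and $\mu_-$ be the restrictions of $\mu$ to $\{u>0\}$ and $\{u<0\}$, and put
\[
\EE=\int\min\{g,1\}\,d\mu,\qquad \EE_+=\int\min\{g,1\}\,d\mu_+ .
\]
As functions of the ratio $\hg/g$, the following inequalities are elementary:
\begin{equation}\label{elem}
f\min\{1,u^2/g^2\}\lesssim\frac{d\mu}{dx}\lesssim\min\{1,|u|/g\}\,|\hf-f| .
\end{equation}
Treating $g\le16$ and $g>16$ separately, we also obtain
\begin{equation}\label{flat}
\int_{\min\{g,\hg\}\le8}\min\{1,u^2\}\,dx\lesssim\EE .
\end{equation}

Finally, $A\ge32$ is a dyadic parameter. We write $\xi[x]$ for any nonnegative random variable with expectation at most $C_Ax$, where $C_A$ depends only on $d$, $r$ and $A$.

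\subsection{Geometric and probabilistic tools.}
For a convex body $K$ and $x\in\operatorname{int}K$, let $M_x=(K-x)\cap(x-K)$, so that $x+M_x$ is the Macbeath region at $x$. Convexity gives, for $0<\delta<1$,
\begin{equation}\label{mac}
y\in x+\delta M_x\quad\Longrightarrow\quad(1-\delta)M_x\subset M_y\subset(1+\delta)M_x .
\end{equation}
We use the wet part inequality of B\'ar\'any and Larman (1988), surveyed in B\'ar\'any (2008):
\begin{equation}\label{wet}
|\{x\in K:|M_x|\le v\}|\lesssim|K|^{(d-1)/(d+1)}v^{2/(d+1)} .
\end{equation}
It enters through a dyadic summation. Suppose that positive numbers $V_i\lesssim1$ satisfy $\sum_{V_i\le v}V_i\lesssim v^{2/(d+1)}$ for all $v$. Then, for fixed $\omega>0$,
\begin{equation}\label{sum}
\sum_iV_i\min\{1,(xV_i)^{-\omega}\}\lesssim\min\{1,x^{-\min\{\omega,2/(d+1)\}}\},
\end{equation}
with an extra factor $\log(e+x)$ if $\omega=2/(d+1)$.

The next construction is the packing argument of Ewald, Larman and Rogers (1970).

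\begin{lemma}\label{l:cover}
Let $|K|\lesssim t^d$ and $0<\delta\le1/20$. There are countably many points $x_i\in\operatorname{int}K$ with the following properties, where $M_i=M_{x_i}$ and $V_i=t^{-d}|M_i|$.
\begin{itemize}
\item[(a)] The sets $x_i+\delta M_i$ cover $\operatorname{int}K$, and $\sum_{V_i\le v}V_i\lesssim\delta^{-d}v^{2/(d+1)}$.
\item[(b)] For any convex $C$, the union of those $x_i+\delta M_i$ for which $x_i+2\delta M_i$ meets both $C$ and its complement has volume $\lesssim\delta|K\setminus C|$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximal family for which the sets $x_i+(\delta/3)M_i$ are disjoint. Part (a) follows from (\ref{mac}) and (\ref{wet}).

For (b), take also such a family $\{y\}$ with $1/20$ in place of $\delta$. By (\ref{mac}) and comparison of volumes, the sets $y+M_y/2$ have bounded overlap. Suppose $x_i\in y+M_y/20$ is one of the points in (b). Then $x_i+\delta M_i\subset p+4\delta M_y$ for some $p\in\partial C\cap(y+M_y/4)$. After a linear map making $M_y$ comparable to the unit ball, $\partial C$ has bounded surface area in $y+M_y$. So the sets belonging to $y$ cover volume $\lesssim\delta|M_y|$. On the other hand, a supporting hyperplane at $p$ shows that $|(y+M_y/2)\setminus C|\gtrsim|M_y|$. Sum over $y$.
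\end{proof}

For a Borel set $N$, let $\Delta(N)=\sup_C|(Q_m-Q)(C\cap N)|$, the supremum being over convex $C$. This supremum, like the others below, can be restricted to a countable family. If $\varphi$ is convex and $\varphi\ge-a$ on $N$, integration over level sets gives
\begin{equation}\label{level}
|(Q_m-Q)(\min\{\varphi,a\}\one_N)|\lesssim a\Delta(N).
\end{equation}
This reduction to convex sets is the device used for maximum likelihood by Carpenter et al.\ (2018), Kur, Dagan and Rakhlin (2019) and Han (2021).

\begin{lemma}\label{l:disc}
Suppose that $N$ lies in a convex body $D$ and that $f\le q/|D|$ on $N$. For fixed $0<b<1/2$ with $b\le2/(d+1)$,
\[
\E\Delta(N)\lesssim q\min\{1,(mq)^{-b}\},\qquad
\E\sup_C(Q_m-2Q)(C\cap N)\lesssim q\min\{1,(mq)^{-\nu}\}.
\]
\end{lemma}

\begin{proof}
We may assume that $mq$ is large. Let $\Gamma(\eps)$ be the $L_1(Q)$ bracketing entropy of the sets $C\cap N$. After an affine normalization of $D$, Dudley (1999, Section 8.4) gives $\Gamma(\eps)\lesssim(q/\eps)^{(d-1)/2}$ for $d\ge2$. For $d=1$ any positive exponent will do.

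The chaining inequality of Kur, Dagan and Rakhlin (2019, Section 2) states, in our normalization, that
\[
\E\Delta(N)\lesssim\eps+m^{-1/2}\int_\eps^q(\Gamma(x)/x)^{1/2}dx\qquad\text{if }\Gamma(\eps)\le m\eps/3 .
\]
For the first bound use $\Gamma(x)\lesssim(q/x)^{1/b-1}$ and let $\eps$ be a large multiple of $q(mq)^{-b}$.

For the second, every upper bracket $B$ satisfies $\E\exp\{m(Q_m-2Q)(B)\}\le1$. The expectation is therefore at most $2\eps+\Gamma(\eps)/m$. Use $\Gamma(\eps)\lesssim(q/\eps)^{1/\nu-1}$ and take $\eps=q(mq)^{-\nu}$.
\end{proof}

Let $b_0=\min\{1/2,2/(d+1)\}$ and $\sigma=4b_0/(2+db_0)$. Thus $\sigma=\nu$ for $d\le2$, and $\sigma=4/(2d+1)>\nu$ for $d\ge3$.

\begin{lemma}\label{l:local}
Let $B$ be a symmetric convex body, and let $D\subset x+B$ be a Borel set with $Q(D)\le q$. Let $\varphi$ range over the nonnegative functions on $D$ that are differences of two convex functions from $x+2B$ to $[0,A]$. For $\lambda\ge A^{-2}$,
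\[
\sup_\varphi\bigl\{(Q-Q_m)(\varphi\one_D)-\lambda Q(\varphi^2\one_D)\bigr\}
=\xi\bigl[q\lambda^{-1}\min\{1,(mq\lambda^{-d/2})^{-\sigma}\}\bigr].
\]
If also $\lambda\le1/A$, the same holds with $Q_m-Q$ in place of $Q-Q_m$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $A$. The bound $q/\lambda$ follows from $\varphi-\lambda\varphi^2\le1/(4\lambda)$ in the first case and from $\varphi\le A$ in the second. So let $w=mq\lambda^{-d/2}\ge1$, and set
\[
\eps=\lambda^{-1}w^{-\sigma/2},\qquad \pi(\eta)=\eta^{-d/2}/(mq).
\]
Then $\pi(\eps)^{b_0}=\lambda\eps\le1$.

After an affine normalization of $B$, the convex functions involved are uniformly Lipschitz on $x+B$. By Bronshtein (1976), the class therefore has $\eta$-nets in the supremum norm of log-cardinality $\lesssim\eta^{-d/2}$. Chain through the dyadic scales from $\eps$ down to the scale where $\pi(\eta)\asymp1$. By Bernstein's inequality, the links at scale $\eta$ contribute in expectation
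\[
\lesssim q\eta\{\pi(\eta)^{1/2}+\pi(\eta)\}\lesssim q\eta\,\pi(\eta)^{b_0}.
\]
The final remainder is at most $\eta(Q_m+Q)(D)$, and obeys the same bound. Since $db_0/2<1$, the total is $\lesssim q\eps\pi(\eps)^{b_0}=q\lambda\eps^2$.

Let $\varphi_0$ be the approximant of $\varphi$ in the $\eps$-net. Then $Q(\varphi^2\one_D)\ge Q(\varphi_0^2\one_D)/2-q\eps^2$. Since $e^z\le1+z+z^2$ for $z\le1$, in either case of the lemma we have
\[
\E\exp\bigl\{\tfrac{\lambda m}2\bigl[\pm(Q-Q_m)(\varphi_0\one_D)-\tfrac\lambda2Q(\varphi_0^2\one_D)\bigr]\bigr\}\le1 .
\]
The maximum of the square bracket over the net thus has expectation $\lesssim q\pi(\eps)/\lambda\le q\lambda\eps^2$. Finally, $q\lambda\eps^2=q\lambda^{-1}w^{-\sigma}$.
\end{proof}

\subsection{Two test functions.}
Choose a dense sequence $a_1,a_2,\dots$ in $\operatorname{int}K_1$, and affine functions $\ell_j\le g$ with $\ell_j(a_j)=g(a_j)$. Let $F_J$ be the lower convex hull of the points $(X_i,\hg(X_i))$, $i\le n$, and $(a_j,g(a_j))$, $j\le J$. Define the convex functions
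\[
G=\sup_j\ell_j,\qquad F=\max\{G,\lim_JF_J\}.
\]
We have $G\le g$ and $F_J\le\hg$ everywhere, and $F=G=g$ on $\operatorname{int}K_1$. On $\HH$ put
\[
h=(G-\hg)_+,\qquad k=\min\{(\hg-F)_+,1\},
\]
and let both vanish off $\HH$.

On $\HH$ we have $h=\max\{G,\hg\}-\hg$ and $h-k=\max\{F,\hg-1\}-\hg$. Proposition~\ref{p:var} gives $\Lambda(h)\ge0$ and $\Lambda(k)\le\Lambda(h)$. Moreover $(Q_m-Q)h=\Lambda(h)+\int h(\hf-f)$, and the last integrand is nonnegative. With (\ref{elem}) this yields
\begin{equation}\label{basic}
\int_{K_1}g\,d\mu_+\lesssim(Q_m-Q)h,\qquad\Lambda(k)\le(Q_m-Q)h .
\end{equation}
The next two lemmas control $k$ and $h$ away from $K_1$.

\begin{lemma}\label{l:k}
For $t\ge2$, $\int_{K_t\setminus K_1}k^2dx\lesssim t^d\EE$.
\end{lemma}

\begin{proof}
By monotone convergence it suffices to bound the integral of $\min\{\hg-F_J,1\}^2$ over $\HH\cap K_t\setminus K_1$. Triangulate the domain of $F_J$ into simplices on which $F_J$ is affine. Each vertex is either an $a_j$ at which $F_J=g$, or an $X_i$ at which $F_J=\hg$. A simplex with only vertices of the first kind lies in $K_1$. On one with only vertices of the second kind, $F_J=\hg$.

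In any other simplex, write an interior point uniquely as $y=(1-\lambda)a+\lambda b$, with $a$ and $b$ in the faces spanned by the two kinds of vertices. For $0<p\le1$ put $y_p=a+p(y-a)$. The volume element is proportional to $(1-\lambda)^i\lambda^j\,d\lambda\,da\,db$ with $i+j=d-1$. Hence $y\mapsto y_p$ maps the simplex injectively into itself, with Jacobian at least $p^d$. Take $p=1/(2t)$. Then $y_p,y_{2p}\in K_2$ for $y\in K_t$.

Suppose that $\hg(y_p)<\infty$. On $[y_p,b]$ the function $e=\hg-F_J$ is convex, nonnegative and zero at $b$. So $e(y_p)\ge e(y_{2p})\ge e(y)$. The function $w=g-F_J$ is convex on $[a,y]$ with $w(a)\le0$, so $2w(y_p)\le w(y_{2p})$. Since $u=w-e$, we get $u(y_{2p})-2u(y_p)\ge e(y)$. Thus
\[
\min\{e(y),1\}\le2\min\{|u(y_p)|,1\}+\min\{|u(y_{2p})|,1\},
\]
and this is trivially true also when $\hg(y_p)=\infty$. Square, integrate, change variables and use (\ref{flat}).
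\end{proof}

\begin{lemma}\label{l:h}
$(Q_m-Q)(h\one\{G>8\})\le\EE/A+\xi[\Theta(m)]$.
\end{lemma}

\begin{proof}
By monotone convergence and Fatou's lemma, we may replace $G$ by $\max_{j\le J}\ell_j$, also in the definition of $h$, provided the bounds do not depend on $J$. Put $e_j=g-\ell_j\ge0$.

\emph{Step 1: sections.} For dyadic $s\le1$ let
\[
S_j=S_j(s)=\{z\in K_4:e_j(z)\le s\},\qquad B_j=\tfrac78a_j+\tfrac1{16}c_j+\tfrac1{16}S_j,
\]
where $c_j$ is the centroid of $S_j$. By convexity, $S_j(Ls)\subset a_j+L(S_j-a_j)$ for $L\ge1$. Also $B_j\subset K_2$, and $e_j\le s/8$ on $B_j$. A nonnegative affine function on $S_j$ is at most $d+1$ times its value at $c_j$. It is therefore at most $16(d+1)$ times its value at any point of $B_j$.

Call $j$ and $j'$ \emph{neighbors} if $|\ell_j-\ell_{j'}|\le C_0s$ on $S_j\cup S_{j'}$, where $C_0=48(d+1)$. Since $\ell_j-\ell_{j'}+s\ge0$ on $S_j$, we have the following criterion:
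\begin{equation}\label{crit}
\min_{B_j}(\ell_j-\ell_{j'})\le2s\ \text{ and }\ \min_{B_{j'}}(\ell_{j'}-\ell_j)\le2s\quad\Longrightarrow\quad j,j'\text{ are neighbors.}
\end{equation}
In particular, $j$ and $j'$ are neighbors if $B_j$ meets $B_{j'}$. For neighbors, $S_{j'}\subset S_j((C_0+1)s)$. So each section lies in a bounded dilate of the other, and $|S_j|\asymp|S_{j'}|$.

Choose a maximal set $I_s$ of indices no two of which are neighbors, and assign each $j$ to a neighbor in $I_s$. Given $i\in I_s$, only boundedly many $i'\in I_s$ can be reached from $i$ in three neighbor steps. Indeed, for a suitable constant $C$ all such $i'$ satisfy $S_{i'}\subset S_i(Cs)$ and $|\ell_{i'}-\ell_i|\lesssim s$ on $S_i(Cs)$. They are also $C_0s$-separated in the supremum norm on $S_i(Cs)$, and the affine functions form a space of dimension $d+1$.

\emph{Step 2: a decomposition of $h$.} Let $Y=\{G>8,\ g<\infty\}$. For $y\in Y$ let $j(y)$ be the first index with $\ell_j(y)=G(y)$, and put
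\[
z^y=z+\frac{y-z}{G(y)},\qquad\kappa(y)=\inf_{z\in K_2}\{e_{j(y)}(z)+e_{j(y)}(z^y)\}.
\]
Set $Y_1=Y$ and $Y_s=\{y\in Y:\kappa(y)<s\}$ for $s<1$. Since $h\le G$ on $Y$,
\[
h\one_Y=\sum_{s\le1}h_s,\qquad h_s=\min\{h,sG\}\one_{Y_s}-\min\{h,sG/2\}\one_{Y_{s/2}}\ge0 .
\]
For $i\in I_s$ let $Y_{s,i}$ be the set of $y\in Y_s$ with $j(y)$ assigned to $i$, and let $V_{s,i}=s|S_i|\lesssim1$. We discard the pairs $(s,i)$ for which $Y_{s,i}$ is empty. These sets and numbers are not random. Call $(s,i)$ \emph{active} if $h_s$ does not vanish identically on $Y_{s,i}$. We claim that
\begin{equation}\label{active}
\sum_{(s,i)\text{ active}}sV_{s,i}\lesssim\EE .
\end{equation}

For an active pair choose $y\in Y_{s,i}$ with $h_s(y)>0$, and let $j=j(y)$. Then $h(y)>0$ and $\kappa(y)+h(y)/G(y)\ge s/2$. Suppose that $z\in B_j$ and $|u(z)|<s/8$. Then $(\hg-\ell_j)(z)\le s/4$, and convexity gives
\[
(\hg-\ell_j)(z^y)\le s/4-h(y)/G(y).
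\]
Also $e_j(z^y)\ge\kappa(y)-s/8$ and $\ell_j(z^y)\le3$. Hence $u(z^y)\ge s/8$ and $\hg(z^y)\le4$. So for every $z\in B_j$, either $z$ or $z^y$ lies in
\[
U_s=\{\min\{g,\hg\}\le4,\ |u|\ge s/8\}.
\]
Writing $B_j^y=\{z^y:z\in B_j\}$, we conclude that $|U_s\cap B_j|+|U_s\cap B_j^y|\gtrsim|S_i|$.

For fixed $s$, the sets $B_j$ chosen for the active pairs have bounded overlap, by Step 1. So do the sets $B_j^y$, by the monotonicity argument familiar from optimal transport. Suppose that $x=z^y=(z')^{y'}$ with $z\in B_j$ and $z'\in B_{j'}$, and let $\ell=\ell_j-\ell_{j'}$. Then $\ell(y)\ge0\ge\ell(y')$ and $\ell(z')\le e_{j'}(z')\le s$. Consequently
\[
(1-1/G(y))\,\ell(z)\le\ell(x)\le s,
\]
so $\ell(z)\le2s$. By symmetry and (\ref{crit}), $j$ and $j'$ are neighbors, and Step 1 applies again.

The left side of (\ref{active}) is therefore $\lesssim\sum_{s\le1}s^2|U_s|$, which is $\lesssim\EE$ by (\ref{flat}).

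\emph{Step 3: counting the pairs.} Let $y\in Y_{s,i}$ and $j=j(y)$. We can write
\begin{equation}\label{ray}
y=z+\tau(y)(z'-z),\qquad z,z'\in S_j,\qquad G(y)\le\tau(y)\le g(y).
\end{equation}
For $s=1$, take $z=a_j$ and $\tau(y)=g(y)$. For $s<1$, take $z\in K_2$ with $e_j(z)+e_j(z^y)<s$, and let $z'=z^y$ and $\tau(y)=G(y)$. In this second case
\begin{equation}\label{long}
\ell_j(z')-\ell_j(z)=1-\ell_j(z)/G(y)\ge3/4 .
\end{equation}

Now let $x\in B_i$ and $g(x)+s/2<\zeta\le g(x)+s$, so that $\zeta\le3$. If $x\pm w\in K_\zeta$, then $\ell_i(x\pm w)\le\zeta\le\ell_i(x)+2s$. The Macbeath region of $K_\zeta$ at $x$ thus lies in
\[
S_i((C_0+1)s)\cap\{|\ell_i-\ell_i(x)|\le2s\}.
\]
This set has volume $\lesssim V_{s,i}$. That is clear when $s>1/(8C_0)$. For smaller $s$, (\ref{long}) shows that $\ell_i$ varies by at least $1/2$ on the convex body $S_i((C_0+1)s)$, so the slab occupies a fraction $\lesssim s$ of it.

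The points $(x,\zeta)$ just described form a set of measure $\asymp V_{s,i}$, and these sets are disjoint for different pairs $(s,i)$. Integrating (\ref{wet}) for $K_\zeta$ over $\zeta\le3$ gives
\begin{equation}\label{count}
\sum_{V_{s,i}\le v}V_{s,i}\lesssim v^{2/(d+1)} .
\end{equation}

\emph{Step 4: fluctuations.} Fix $(s,i)$ and write $V=V_{s,i}$, $a=|S_i|$ and $N_t=\{y\in Y_{s,i}:t/2<\tau(y)\le t\}$, $t\ge16$. By (\ref{ray}), $N_t$ lies in a convex body of volume $\lesssim t^da$. On $N_t$ we have $f\lesssim t^{-r}$, $G\le t$ and $|G-\ell_i|\lesssim st$.

For $s'\in\{s,s/2\}$ and a large constant $C$, we have on $N_t$
\[
\min\{h,s'G\}=\min\bigl\{\max\{G,\hg\}-\ell_i,\,Cst\bigr\}-\min\bigl\{\max\{(1-s')G,\hg\}-\ell_i,\,Cst\bigr\}.
\]
So (\ref{level}) gives
\[
(Q_m-Q)(h_s\one_{Y_{s,i}})\lesssim sZ_{s,i},\qquad Z_{s,i}=\sum_tt\{\Delta(N_t)+\Delta(N_t\cap Y_{s/2})\}.
\]
Only active pairs contribute. By (\ref{active}), there is $\theta\asymp1/A$ such that
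\begin{equation}\label{offset}
(Q_m-Q)(h\one_Y)\le\EE/A+C\sum_{s,i}s(Z_{s,i}-\theta V_{s,i})_+ .
\end{equation}

Let $\omega=\min\{\gamma-1,\,9/10,\,4/(2d+1)\}$. Choose $b$ as in Lemma~\ref{l:disc} with $b>\omega/(1+\omega)$. That lemma applies to $N_t$ and its subsets with $q\asymp at^{-1-\omega}$. We show that
\begin{equation}\label{cell}
s\,\E(Z_{s,i}-\theta V)_+\le C_AV\min\{1,(mV)^{-\omega}\}.
\end{equation}
The terms of $Z_{s,i}$ with $t>mV$ have total expectation $\lesssim a\min\{1,(mV)^{-\omega}\}$, which suffices because $sa=V$. There are no other terms unless $mV>1$. In that case let $Z'$ be their sum. Lemma~\ref{l:disc} gives
\[
\E Z'\lesssim a\sum_tt^{-\omega}\min\{1,(mat^{-1-\omega})^{-b}\}\lesssim a(ma)^{-\omega/(1+\omega)} .
\]
Adding or removing an observation in $N_t$ changes $Z'$ by at most $2t/m$. The Efron--Stein inequality therefore gives
\[
\operatorname{Var}Z'\lesssim m^{-1}\sum_{t\le mV}t^2Q(N_t)\lesssim(a/m)(mV)^{1-\omega}.
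\]
Now $(Z'-\theta V)_+\le C_A\{(Z'-\E Z')^2/V+(\E Z')^{1+\omega}/V^\omega\}$. Each term in braces has expectation $\lesssim a(mV)^{-\omega}$, and this proves (\ref{cell}).

By (\ref{count}) and (\ref{sum}), the sum of (\ref{cell}) over all pairs is at most $C_A\Theta(m)$. With (\ref{offset}) this completes the proof.
\end{proof}

\subsection{The upper bounds.}\label{a:upper}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t:main}]
For each dyadic $t\ge1/R$ with $|K_t|>0$, apply Lemma~\ref{l:cover} to $K_t$ with $\delta=A^{-2}$. This partitions $L_t$, up to a null set, into nonrandom cells $D_i\subset x_i+\delta M_i$. Let $C_t=\{\hg\le At\}$. Call a cell \emph{inner}, \emph{outer} or \emph{crossing} according as $x_i+2\delta M_i$ is contained in $C_t$, is disjoint from $C_t$, or neither.

Put $\chi_t=t^{-r}|K_t\setminus C_t|$. By (\ref{elem}), $\chi_t\lesssim\int_{K_t}(g/t)^rd\mu$. Hence, using Lemma~\ref{l:cover}(b) for the second bound,
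\begin{equation}\label{cross}
\sum_t\min\{t,1\}\chi_t\lesssim\EE,\qquad Q(\text{crossing cells of }L_t)\lesssim A^{-2}\chi_t .
\end{equation}
Lemma~\ref{l:local} applies to each cell, or to any nonrandom subset of it, with $q\asymp t^{-r}|M_i|$. By Lemma~\ref{l:cover}(a) and (\ref{sum}), the sum of its suprema over the cells of $L_t$, multiplied by $t$, is
\begin{equation}\label{layer}
\xi\bigl[t^{1-\gamma}\lambda^{-1}\Psi(mt^{-\gamma}\lambda^{-d/2})\bigr].
\end{equation}
We abbreviate $\Xi=\Theta(m)+\sum_{1/R\le t\le1}t^{1-\gamma}\Psi(mt^{-\gamma})$.

\emph{Step 1: overestimation.} We bound $(Q_m-Q)h$. The region $\{G>8\}$ is covered by Lemma~\ref{l:h}.

On $\{G\le8,\ g>A\}$ we have $h\le8\one\{\hg<8\}$. Apply the second part of Lemma~\ref{l:disc} to each layer, with $q\asymp t^{-\gamma}$. By (\ref{flat}), this region contributes at most
\[
16A^{-r}|\{\hg<8,\ g>A\}|+\xi[\Psi(m)]\lesssim\EE/A+\xi[\Xi].
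\]

On $\{G\le8\}\cap L_t$ with $t\le A$, use Lemma~\ref{l:local} with $\lambda=A^{-2}$. On outer cells $h=0$. On inner cells take $\varphi=h/t=(\max\{G,\hg\}-\hg)/t$. Here $tf\varphi^2\lesssim g\,d\mu/dx$, so the quadratic terms total $\lesssim A^{-2}\int_{K_A}g\,d\mu\le\EE/A$. On a crossing cell bound the contribution by $t$ times its $Q_m$-measure, and take $\varphi=1$. The resulting $Q$-measures total $\lesssim\EE/A$ by (\ref{cross}). Adding (\ref{layer}) and recalling (\ref{basic}), we obtain
\begin{equation}\label{plus}
\int_{K_1}g\,d\mu_+\lesssim(Q_m-Q)h\lesssim\EE/A+\xi[\Xi].
\end{equation}

\emph{Step 2: underestimation.} Define $k'$ on $L_t$ to be $\min\{k,t\}$ on inner cells, $t$ on outer cells if $t\le1$, and $0$ otherwise. Then $k'\le k$ on $\HH$, so (\ref{basic}) gives
\begin{equation}\label{lowbasic}
\int(k'f-k\hf)\le(Q-Q_m)k'+(Q_m-Q)h .
\end{equation}

We first bound the left side from below. In $K_1$ we have $k\hf\le(\hg-g)_+\hg^{-r}\le gf/4$, because $r\ge2$. At a point of an inner or outer cell of $K_1$, either $k'=t\ge g$, or $k'=k=\min\{(\hg-g)_+,1\}$. In both cases $k'f-k\hf\gtrsim g\,d\mu_-/dx$, by (\ref{elem}). On the crossing cells of $K_1$, both $k\hf$ and $g\,d\mu_-/dx$ are at most $gf$. Their integrals there are $\lesssim\EE/A$ by (\ref{cross}).

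Outside $K_1$ the integrand is at least $-k(\hf-f)_+$ on inner cells, at least $-k(\hf-f)_+-f$ on crossing cells, and at least $-(At)^{-r}$ on outer cells. Lemma~\ref{l:k} gives $Q(k^2\one_{L_t})\lesssim t^{-\gamma}\EE$. So, by the Cauchy--Schwarz inequality,
\[
\int_{K_1^c}k(\hf-f)_+\le2\{Q(k^2\one_{K_1^c})\,\EE_+\}^{1/2}+\EE_+\lesssim\EE/A+A\EE_+ .
\]
Together with (\ref{cross}), these bounds show that
\begin{equation}\label{gain}
\int_{K_1}g\,d\mu_-\lesssim\int(k'f-k\hf)+C(\EE/A+A\EE_+).
\end{equation}

Next we bound $(Q-Q_m)k'$ by Lemma~\ref{l:local} with $\varphi=k'/t$. This $\varphi$ is admissible: it is constant on outer and crossing cells, and on inner cells
\[
k'=\max\{F,\hg\}-\max\{F,\hg-\min\{t,1\}\}.
\]
For $t\le1$ take $\lambda=1/A$. Since $\varphi\le\min\{1,|u|/g\}$, these layers contribute $\lesssim\EE/A+\xi[\Xi]$.

For $t>1$ take $\lambda=t^{1+\gamma-\eta}/A$ with a small $\eta>0$. By Lemma~\ref{l:k}, the quadratic term satisfies $t\lambda Q(\varphi^2\one_{L_t})\lesssim t^{-\eta}\EE/A$, which is summable. By (\ref{reg}), the term (\ref{layer}) is
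\[
\xi\bigl[\Psi(m)\,t^{\,1-\gamma+\gamma\nu-(1-d\nu/2)(1+\gamma-\eta)}\bigr].
\]
At $\eta=0$ the exponent equals $(2-4\gamma)/5$ for $d=1$ and $d(1-\gamma)/(d+1)$ for $d\ge2$. It is therefore negative for some $\eta>0$ depending only on $d$ and $r$, and these terms sum to $\xi[\Psi(m)]$. Combining this with (\ref{plus}), (\ref{lowbasic}) and (\ref{gain}) gives
\begin{equation}\label{minus}
\int_{K_1}g\,d\mu_-\lesssim\EE/A+A\EE_++\xi[\Xi].
\end{equation}

\emph{Step 3: summation over levels.} Return to the original scale, where $\min g=1$. Let $c=(1-\nu)/2$, $W_\pm=\int g^cd\mu_\pm$ and $W=W_++W_-$. Then $H^2(\hf,f)\le W$. Also $W<\infty$ almost surely, because $\int gf<\infty$ and $g$ is bounded on $\HH$.

Multiply (\ref{plus}) and (\ref{minus}) by $R^{c-\gamma}$ and sum over $R\ge2$. The factor $R^{-\gamma}$ undoes the rescaling of $\mu$, and
\[
\sum_RR^c(g/R)\one\{g\le R\}\asymp\sum_RR^c\min\{g/R,1\}\asymp g^c .
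\]
Writing $T=tR$ and using (\ref{reg}) and $c<\gamma(1-\nu)$, we also have
\[
\sum_RR^{c-\gamma}\,\Xi=\sum_RR^{c-\gamma}\Theta(nR^{-\gamma})+\sum_R\sum_{1\le T\le R}R^{c-1}T^{1-\gamma}\Psi(nT^{-\gamma})\lesssim\Theta(n).
\]
Use (\ref{plus}) with $A^2$ in place of $A$, and (\ref{minus}) as it stands. The result is
\[
W_+\lesssim W/A^2+\xi[\Theta(n)],\qquad W_-\lesssim W/A+AW_++\xi[\Theta(n)].
\]
Hence $W\le CW/A+\xi[\Theta(n)]$, with $C$ independent of $A$. Taking $A\ge2C$ gives $\E W\lesssim\Theta(n)$.
\end{proof}

\subsection{The lower bounds.}
The bound $\Risk_n\gtrsim n^{-\nu}$ follows from Theorem 1 of Kim and Samworth (2016), since $\FF_r$ contains the log-concave densities. Two constructions give the rest.

\begin{proof}[Proof of Theorem \ref{t:heavy} and of the bound $\Risk_n\gtrsim n^{-(r-d-1)}$ for $r>d+1$]
Let $l=d$ if $r>d$, and $l=d-1$ if $r=d$. Put $\gamma=r-l$. Write $x'$ for the first $l$ coordinates of $x$. Let $g(x)=c(1+\|x'\|)$ on $\RR^l\times[0,1]^{d-l}$, with $c$ chosen so that $f=g^{-r}$ is a density.

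Convex functions that converge almost everywhere to a finite limit on an open convex set converge locally uniformly there [Rockafellar (1970), Theorem 10.8]. Arguing along subsequences, we find $c_1>0$ such that $H^2(\hf,f)<c_1$ implies $|\hg-g|\le c/4$ on $\{\|x'\|\le1\}\times[1/4,3/4]^{d-l}$. Convexity along rays from the center of this set then gives $\hg(x)\ge c\|x'\|/2$ for $\|x'\|\ge2$.

Let $T=\max_i\|X_i'\|$. The density $\hf$ is supported on $\HH$ and has the sample mean as its mean. So $H^2(\hf,f)<c_1$ and $T\ge1$ imply
\begin{equation}\label{mean}
\Bigl\|\frac1n\sum_iX_i'\Bigr\|\le C\Bigl(1+\int_1^Tt^{-\gamma}dt\Bigr).
\end{equation}
Conditionally on the norms $\|X_i'\|$, the left side is at least $T/n$ with probability at least $1/2$. To see this, change the sign of the longest $X_i'$.

Let $t_n$ be a large multiple of $n$, $n\log n$ or $n^{1/\gamma}$, according as $\gamma>1$, $\gamma=1$ or $\gamma<1$. If $T\ge t_n$, then $T/n$ exceeds the right side of (\ref{mean}). Therefore
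\[
\mathbb P\{H^2(\hf,f)\ge c_1\}\ge\tfrac12\mathbb P\{T\ge t_n\}\asymp\min\{1,nt_n^{-\gamma}\},
\]
which is of order $n^{1-\gamma}$, $1/\log n$ or $1$ in the three cases.
\end{proof}

\begin{proof}[Proof of the bound $\Risk_n\gtrsim n^{-\nu}\log n$ for $r=r_*$ and $d\ge2$]
Now $\gamma=(d+3)/(d+1)$. Keep $g(x)=c(1+\|x\|)$, and let $P=f\,dx$. For an observation $y$, let $Z=\sum_tt\Delta(L_t)$, where $\Delta$ is computed from $P$ and the empirical measure of the other $n-1$ observations. Lemma~\ref{l:disc} gives $\E Z\lesssim n^{-2a}$ for some $a>0$. Fix $0<a'<\min\{a/\gamma,\,1-1/\gamma\}$.

For dyadic $p\in[n^{-a'},1]$, let $E_p$ be the following event: some observation $y$ has $pn\le\|y\|<2pn$, all the others have norm less than $n^{1-a'}$, and $Z\le n^{-a}$. There are $\asymp\log n$ such events. They are disjoint, and $\mathbb P(E_p)\asymp n^{1-\gamma}p^{-\gamma}$ for large $n$. Since $\gamma-1=\nu$, it suffices to show that $H^2(\hf,f)\gtrsim p^\gamma$ on $E_p$.

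Let $v=y/\|y\|$ and $\eps=(c_0p)^{2/(d+1)}$, where $c_0$ is a small constant. Then $\eps\le1/2$ and $\eps^{(d+3)/2}=c_0p\eps=(c_0p)^\gamma$. Define
\[
g_\eps(x)=c+c\sup\{w\cdot x:\|w\|\le1,\ w\cdot v\le1-\eps\}.
\]
This convex function satisfies $(1-\eps)g\le g_\eps\le g$ and $g_\eps(y)=g(y)-c\eps\|y\|$. It equals $g$ outside a cone of solid angle $\asymp\eps^{(d-1)/2}$. Put
\[
\varphi=\max\{g_\eps-\hg,\,-\eps\hg\},\qquad\tilde\varphi=\max\{\varphi,\,-2\eps g\}.
\]
Since $\varphi+\hg$ is convex on $\HH$, we have $\Lambda(\varphi)\ge0$.

Where $\hg\ge2g$ we have $\tilde\varphi=-2\eps g$ and $\tilde\varphi f-\varphi\hf\le0$, the product $\varphi\hf$ being zero off $\HH$. Elsewhere $\tilde\varphi=\varphi$. There $\varphi(f-\hf)$ is positive only if $g_\eps<\hg<g$, in which case it is $\lesssim\eps^2gf$. Hence
\[
P\tilde\varphi-\int\varphi\hf\lesssim\eps^{(d+3)/2}.
\]
On the convex set $K_t\cap\{\hg\le2t\}$, the function $\tilde\varphi$ is a difference of convex functions of size $\lesssim t$. On the rest of $K_t$ it equals $-2\eps g$. Integrating over level sets as in (\ref{level}), we obtain
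\[
0\le P_n\tilde\varphi-\int\varphi\hf\le\tilde\varphi(y)/n+C\bigl(Z+1/n+\eps^{(d+3)/2}\bigr).
\]
On $E_p$, for large $n$, the last term is at most $2Cc_0p\eps$. If $c_0$ is small enough, this forces $\tilde\varphi(y)\ge-c\eps\|y\|/4$. By the definition of $\tilde\varphi$, it follows that $\hg(y)\le g(y)-c\eps\|y\|/2$.

Let $\ell(x)=c(1+v\cdot x)$, the tangent to $g$ at $y$. The set of $z$ with $\|z\|\le1$ and $(g-\ell)(z)\le c\eps/8$ has volume $\gtrsim\eps^{(d-1)/2}$. For such $z$ put $z'=z+(y-z)/\|y\|$. Either $\hg(z)>g(z)+c\eps/8$, or convexity gives
\[
\hg(z')\le\ell(z')+c\eps/4-c\eps/2\le g(z')-c\eps/4 .
\]
So $|\hg-g|\ge c\eps/8$ on a subset of $\{\|x\|\le2\}$ of volume $\gtrsim\eps^{(d-1)/2}$. By (\ref{elem}), $H^2(\hf,f)\gtrsim\eps^{(d+3)/2}\asymp p^\gamma$. This completes the proof of Theorem~\ref{t:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B08} B\'ar\'any, I. (2008). Random points and lattice points in convex bodies. \emph{Bull. Amer. Math. Soc.} \textbf{45} 339--365.
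\bibitem{BL88} B\'ar\'any, I. and Larman, D. G. (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} \textbf{35} 274--291.
\bibitem{Br76} Bronshtein, E. M. (1976). $\eps$-entropy of convex sets and functions. \emph{Siberian Math. J.} \textbf{17} 393--398.
\bibitem{CDSS} Carpenter, T., Diakonikolas, I., Sidiropoulos, A. and Stewart, A. (2018). Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities. arXiv:1802.10575.
\bibitem{DW16} Doss, C. R. and Wellner, J. A. (2016). Global rates of convergence of the MLEs of log-concave and $s$-concave densities. \emph{Ann. Statist.} \textbf{44} 954--981.
\bibitem{D99} Dudley, R. M. (1999). \emph{Uniform Central Limit Theorems}. Cambridge Univ. Press.
\bibitem{ELR} Ewald, G., Larman, D. G. and Rogers, C. A. (1970). The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space. \emph{Mathematika} \textbf{17} 1--20.
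\bibitem{H21} Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. \emph{Ann. Statist.} \textbf{49} 2642--2671.
\bibitem{HW16} Han, Q. and Wellner, J. A. (2016). Approximation and estimation of $s$-concave densities via R\'enyi divergences. \emph{Ann. Statist.} \textbf{44} 1332--1359.
\bibitem{KS16} Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.} \textbf{44} 2756--2779.
\bibitem{KM10} Koenker, R. and Mizera, I. (2010). Quasi-concave density estimation. \emph{Ann. Statist.} \textbf{38} 2998--3027.
\bibitem{KDR} Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.
\bibitem{R70} Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton Univ. Press.
\end{thebibliography}

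\end{document}
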